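\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{lem}{Lemma}[section]
\newtheorem{df}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathscr E}
\newcommand{\sC}{\mathscr C}
\newcommand{\wtG}{\widetilde G}
\newcommand{\wtK}{\widetilde K}
\newcommand{\wtE}{\widetilde{\mathscr E}}
\newcommand{\fu}{\mathfrak u}
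\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\sV}{\mathsf V}
\newcommand{\sM}{\mathsf M}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}

\title{Embedding the eigenvariety of $\GL_n$ without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real or CM field, and let $\wtG$ be the symplectic or quasi-split unitary group with Siegel Levi subgroup $\GL_n$ over $F$. We prove that, with a tame nebentypus at one auxiliary prime, restriction to the Siegel boundary vanishes below the middle degree for all torsion coefficients. This lets us embed the interior parts of Fu's induction eigenvariety and of eigenvarieties for $\GL_n$ in middle degree eigenvarieties of $\wtG$, with no hypothesis on residual representations. As a global application, we prove Hansen's conjecture that the Galois representations on the eigenvariety of $\GL_n$ are trianguline, for every totally real or CM field and every prime $p$.
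\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Eigenvarieties put the finite slope Hecke eigensystems of a reductive group into $p$-adic families. General constructions are given in \cite{Eme}, \cite{AS}, \cite{Urb}, \cite{Han} and \cite{Fu}. When classical points are Zariski dense, properties of their Galois representations spread to the whole eigenvariety. For $\GL_n$ they are in general not expected to be dense, so one wants to embed the eigenvariety in that of a larger group.

Let $F$ be a totally real or CM field and $G=\mathrm{Res}_{F/\Q}\GL_n$. Let $\wtG$ be accordingly $\mathrm{Sp}_{2n}$ or $U(n,n)$ over the maximal totally real subfield $F^+$, and let $d$ be its middle degree. For imaginary $F$, Fu \cite[Thm 1.3]{Fu} embeds an \emph{induction eigenvariety}, made from the parabolic induction of the completed cohomology of $G$, in the degree $d$ eigenvariety of $\wtG$. He assumes $F^+\neq\Q$ and works at a non-Eisenstein maximal ideal satisfying the conditions of Caraiani--Scholze \cite{CS}. The strongest later result that we know is due to McDonald \cite{McD}. He embeds the eigenvariety of $G$ in an equidimensional eigenvariety of $\wtG$ and deduces that its points are trianguline. He assumes that the maximal ideal is non-Eisenstein and decomposed generic, and that $F$ contains an imaginary quadratic field in which $p$ splits.

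Our aim is to remove the residual hypotheses and to treat all $F$ and $p$. Choose a prime $\ell\neq p$ of good reduction which splits completely in $F$, and a character $\chi$ of $\mathbb F_\ell^\times$ whose order is prime to $2p$ and larger than $n[F:\Q]$. Such pairs always exist. Let $X$ be the locally symmetric space of $\wtG$ with Siegel parahoric level at $\ell$ and level $\wtK_p$ at $p$, and let $Z$ be the standard part of its Siegel boundary (\S\ref{notation}). All coefficient systems on $X$ and $Z$ are twisted by the nebentypus $\chi\circ\det$. We write $H_!$ for interior cohomology, the image of $H_c$ in $H$. In \S\ref{vanishing} we prove the following substitute for the theorem of Caraiani--Scholze.

\begin{thm}\label{A}
For every finite $\wtK_p$-module $V$ with $p$-power torsion coefficients, the restriction $H^i(X,V)\to H^i(Z,V)$ is zero if $i<d$, and its image contains $H^i_!(Z,V)$ if $i\geq d$.
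\end{thm}

The reason is that on the ordinary locus modulo $\ell$ the nebentypus is a Kummer sheaf of the Hasse invariant. This sheaf extends cleanly across the non-ordinary locus, so Artin vanishing applies.

Let $\wtE$ be the eigenvariety of the degree $d$ overconvergent cohomology of $X$, modulo torsion over weight space. It is equidimensional, of the dimension of weight space, and classical points are Zariski dense in it. A \emph{shuffle} is a Borel subgroup $B$ of $\wtG_{\Q_p}$ containing the standard Borel subgroup of $G$. It determines a degree $i(B)$ and a map $j_B$ from eigensystems of $G$ to eigensystems of $\wtG$, given away from $p$ by twisting by $\chi$ and composing with the Satake map. Using \S\ref{local} and \S\ref{comp}, we prove our main theorem in \S\ref{embed}.

\begin{thm}\label{B}
Let $F$, $n$ and $p$ be arbitrary.
\begin{enumerate}
\item The interior part of the induction eigenvariety of degree $d$ is a closed subvariety of the degree $d$ eigenvariety of $\wtG$.
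\item For every shuffle $B$, the map $j_B$ is a closed embedding into $\wtE$ of the reduced eigenvariety of the interior cohomology of $G$ in degree $i(B)$. If $p$ splits completely in $F$, every degree is of this form.
\item Suppose that $F$ is totally real and $n\geq3$, or that $F$ is imaginary, $n\geq2$ and the $p$-adic places of $F^+$ split in $F$. Then every reduced irreducible component of the eigenvariety of $G$ not contained in the boundary eigenvariety is embedded in $\wtE$ by some $j_B$. This includes every component with a point whose Galois representation is irreducible.
\end{enumerate}
\end{thm}

The price for dropping the residual hypotheses is the auxiliary level at $\ell$, which we do not know how to remove. Statement (3) is false for $n=1$ (Remark \ref{sharp}).

Our global application is in \S\ref{app}. A point $x$ of the eigenvariety of $G$ has a semisimple Galois representation $\rho_x$ by \cite{Sch}, \cite{JN}. For $v\mid p$, its weight and its Hecke eigenvalues at $v$ give characters $\eta_1,\dots,\eta_n$ of $F_v^\times$, defined in (\ref{eta}).

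\begin{thm}\label{C}
Let $F$ be any totally real or CM field, $p$ any prime, $x$ any point of the eigenvariety of $G$, and $v\mid p$. Then $\rho_x|_{\Gal_{F_v}}$ is trianguline, with parameter $(\eta_1,\dots,\eta_n)$ up to algebraic characters. Its Sen weights are the weights of the $\eta_j$, and
\[\Hom_{\varphi,\Gamma}\big(\cR(\eta_1\cdots\eta_j),\,\textstyle\bigwedge^jD_{\mathrm{rig}}(\rho_x|_{\Gal_{F_v}})\big)\neq0\qquad(1\leq j\leq n).\]
\end{thm}

The last assertion is the existence of crystalline periods. So this proves part (iii) of Hansen's conjecture \cite[Conj.\ 1.2.2]{Han}, the part that remained open for these fields. The case of $\GL_n$ over $\Q$ is included.

Several ideas are borrowed. Passing to $\wtG$ and separating summands by twisting go back to \cite{HLTT} and \cite{Sch}. Artin vanishing on partially compactified strata is used in \cite{CS}. Degree shifting and the use of the centre come from \cite[\S5]{ACC}. McDonald introduced degree shifting in finite slope and the use of torsion-freeness in the middle degree. Interior cohomology and induction on $n$ are used as in \cite{AHTW}, where local-global compatibility at $p$ is proved for classical cusp forms without residual hypotheses. The vanishing theorem of \cite{AHTW} applies to eigensystems that are generic in characteristic zero, which a general point of an eigenvariety need not be.

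Statements about Galois representations rest on the endoscopic classification \cite{Art}, \cite{Mok}, \cite{KMSW}, whose outstanding inputs are supplied by \cite{AGIKMS} and \cite{HD}. We use them in Theorem \ref{C} and to show that the finite morphisms $j_B$ are closed embeddings.

\section{Notation}\label{notation}
Let $c$ generate $\Gal(F/F^+)$ and put $f=[F^+:\Q]$. The coefficient field $E/\Q_p$ is finite and is enlarged when needed; its ring of integers is $\cO$. Uniformizers correspond to geometric Frobenius elements. Thus the cyclotomic character $\epsilon$ is $z\mapsto N(z)|N(z)|$ on a $p$-adic field, where $N$ is the norm to $\Q_p$. The derivative of a character $\eta$ of $F_v^\times$ is written $\sum_\tau\wt_\tau(\eta)\tau$, and Sen weights are normalized so that $\epsilon$ has weight $1$.

\subsection*{Groups and levels}
Let $\sV=\sV_1\oplus\sV_0\oplus\sV_1^*$ be a skew-hermitian space over $F$. Here $\sV_1=F^n$ and $\sV_1^*$ are isotropic and dual to each other, and $\sV_0$ is their orthogonal complement, of dimension $a$. The introduction concerns $a=0$. To prove Theorem \ref{C} for imaginary $F$ we also need $a=1,2$. We then take $\sV_0$ definite at all infinite places, with unitary group $G'$ quasi-split at $p$.

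Let $\wtG$ be the isometry group of $\sV$, regarded over $\Q$. Let $P$ be the stabilizer of $\sV_1$, with Levi subgroup $G\times G'$. The complex dimension $d$ of the symmetric space of $\wtG$ is $fn(n+1)/2$ if $F=F^+$, and $fn(n+a)$ otherwise.

Fix an integral $\cO_F$-lattice $\Lambda=\Lambda_1\oplus\Lambda_0\oplus\Lambda_1^*$ with $\Lambda_1=\cO_F^n$, together with a compatible basis of $\Lambda\otimes\Z_p$ in which the form is antidiagonal. Tame levels $\wtK^p=\prod\wtK_q$ preserve $\Lambda$, are trivial modulo some integer $\geq3$ prime to $p$, and are decomposed with respect to $P$ and its Levi factors. Subgroups are given the intersected level. Let $S$ be a finite set of primes containing $p$, outside which $F$ is unramified, $\Lambda$ is self-dual and the level is maximal. For a group $H$ we write $X^H$ for its connected symmetric space and $X_H$ for its locally symmetric space, as in \cite[\S2.1]{ACC}.

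Put $g=\frac12\dim_\Q\sV$. Fix $\ell\notin S$ split completely in $F$, and $\chi:\mathbb F_\ell^\times\to\cO^\times$ of order prime to $2p$ and larger than $g$. For example, take a prime $q>\max(g,p)$ and $\ell$ split completely in $F(\mu_q)$. Fix $\C\simeq\overline\Q_\ell$. If $a>0$, the CM type of the definite space $\sV_0$ becomes a set $\Phi$ of primes above $\ell$. Put
\[\Sigma=\Lambda_1/\ell\oplus(\Lambda_0/\ell)_\Phi\subset\Lambda/\ell .\]
Replace $\wtK_\ell$ by the stabilizer of $\Sigma$, which contains $P(\Z_\ell)$, and let $X=X_{\wtG}$. Put
\[Z=P(\Q)\backslash\big(X^P\times P(\mathbb A^{p,\infty})\wtK^p\times\wtG(\Q_p)\big)/\wtK^p\wtK_p .\]
Since $P$ is maximal, $Z$ is open in the Borel--Serre boundary $\partial X$. \emph{Every coefficient system on $X$ and its boundary is tensored with the character $k\mapsto\chi(\det(k|\Sigma))^{-1}$ of $\wtK_\ell$.} On $X_G$ this amounts to twisting eigensystems by the even Dirichlet character $\chi$ composed with $N_{F/\Q}\circ\det$. We write this twist as $x\mapsto x\otimes\chi$.

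\subsection*{Overconvergent cohomology}
Let $H$ be $\wtG$, $G$ or a standard Levi subgroup of either. Let $T$ be the diagonal torus of $H_{\Q_p}$, and let $B=TN$ and $\overline B=T\overline N$ be opposite Borel subgroups over $\Q_p$. We use the same letters for $\Q_p$-points. Roots and Lie algebras are taken over $E$, and $\varrho_B$ is half the sum of the positive roots. A subscript $r$ denotes the integral matrices congruent to $1$ modulo $p^r$. For $r\geq2$ put
\[I=N_rT_0\overline N_0,\quad T^+=\{t:|\alpha(t)|\leq1\text{ for all }\alpha>0\},\quad\Delta=IT^+I=N_rT^+\overline N_0 .\]
We call $t\in T^+$ \emph{strict} if $|\alpha(t)|\leq p^{-1}$ for all $\alpha>0$.

Let $\cW$ be the space of characters of $T_0$ and $\Omega=\mathrm{Sp}\,R$ a connected affinoid open in it. Extend the tautological character arbitrarily to $\kappa:T\to R^\times$, and take $r$ large. Let $\mathbb I=\mathbb N_r\cdot T_0\mathbb T_r\cdot\overline{\mathbb N}_0$, where the bold letters are the affinoid groups over $E$ defined by the same congruences. Let $\mathcal A$ be the module of analytic $R$-valued functions on $\mathbb I$ with $\phi(xt\bar n)=\kappa(t)^{-1}\phi(x)$. It is the Tate algebra over $R$ of the polydisc $\mathbb N_r=\{\prod_{\alpha>0}\exp(p^rx_\alpha e_\alpha):|x_\alpha|\leq1\}$. For a finite $R$-module $M$ put
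\[\cD(M)=\cD^H_\kappa(M)=\Hom_{R,\mathrm{cts}}(\mathcal A,M),\qquad\cD=\cD(R).\]
This is exact in $M$. The monoid $\Delta$ acts on it: $I$ by translation, and $t\in T^+$ by $\kappa(t)^{-1}$ times conjugation on $\mathbb N_r$. On cohomology of level $I$, the operator $u_t=\kappa(t)[ItI]$ does not depend on the extension of $\kappa$.

We use the following standard facts (\cite{AS}, \cite[\S4]{Urb}, \cite[\S\S3--4]{Han}). They hold for $X_H$, its boundary and its boundary strata, with or without compact supports.
\begin{itemize}
\item Cohomology is computed by a complex of finitely many copies of $\cD(M)$. Given $h$, a strict $t$ and a point of $\cW$, this complex has a slope $\leq h$ decomposition for $u_t$ over every small neighbourhood $\Omega$ of the point. The slope $\leq h$ part is a perfect complex over $R$ tensored with $M$.
\item The cohomology of the slope $\leq h$ parts is independent of $r$ and glues to coherent sheaves on the character variety $\widehat T$.
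\item (Control.) Let $\kappa_1$ have finite order, and let $k$ be an algebraic weight deep enough in the dominant chamber in terms of $h$. In weight $\kappa_1k$ the slope $\leq h$ cohomology equals that with coefficients $V_k^\vee\otimes\kappa_1^{-1}$, where $V_k$ has highest weight $k$.
\end{itemize}
\emph{From now on, cohomology with coefficients built from $\cD$ means its slope $\leq h$ part}, with $h$ arbitrarily large and $\Omega$ correspondingly small.

For a Hecke-stable subquotient $\mathcal M$ of these sheaves, the eigenvariety $\sE(\mathcal M)$ is the relative spectrum over $\widehat T$ of the image of the spherical Hecke algebra away from $S$ (and away from $\ell$, for $\wtG$). Its points are pairs $x=(\phi,\delta)$, where $\phi$ is the spherical eigensystem and $\delta(t)$ is the eigenvalue of $u_t$. Conjugation identifies the eigenvarieties for different $B$. A subscript $x$ denotes the completed stalk. We write $\sE_G$ and $\sE_G^\partial$ for the eigenvarieties of $H^*(X_G,\cD)$ and $H^*(\partial X_G,\cD)$.

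\section{Local results}\label{local}
Let $Q=LU$ be a standard parabolic subgroup of $H$. The Borel subgroup $B$ need not lie in $Q$, and we use $B\cap L$ to define $\cD^L$. Put
\[l=\dim(\fu\cap\fn),\qquad\gamma=\det(\mathrm{Ad}\mid\fu\cap\fn):T\to\Q_p^\times .\]

We first count shuffles for $Q=P$. At a place $v\mid p$ of $F$, a shuffle orders the basis of $\sV_v$. This gives a word in letters $\mathtt x,\mathtt o,\mathtt y$ standing for $\sV_1,\sV_0,\sV_1^*$. If $v\neq v^c$ the word is arbitrary and determines the word at $v^c$. If $v=v^c$ it must be invariant under reversal combined with $\mathtt x\leftrightarrow\mathtt y$. Define
\[i(B)=d-l=\sum_{v\mid p\text{ in }F^+}[F_v^+:\Q_p]\,i_v,\]
where $i_v$ is the contribution of one embedding of $F_v^+$.

\begin{lem}\label{count}
If $F=F^+$, then $i_v$ takes all values from $0$ to $n(n+1)/2$. Let $F$ be imaginary. At a split place, $i_v$ takes all values from $0$ to $n^2$, for any $a$. At a non-split place it takes all these values except $2$ and $n^2-2$ if $a=0$, and it takes these two if $a=2$ and $n\geq3$.
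\end{lem}
\begin{proof}
In the symplectic case $i_v$ is an arbitrary sum of distinct elements of $\{1,\dots,n\}$. In the unitary case $i_v+na$ is the number of inversions of the word relative to the order $\mathtt x<\mathtt o<\mathtt y$. This settles split places. For symmetric words with $a=0$ the number of inversions is an arbitrary sum of distinct elements of $\{1,3,\dots,2n-1\}$. By induction on $n$ these sums miss only $2$ and $n^2-2$. Finally $\mathtt{xo}\,\mathtt x^{n-3}\mathtt{yyxx}\,\mathtt y^{n-3}\mathtt{oy}$ has $2n+2$ inversions, so it gives $2$, and its reverse gives $n^2-2$.
\end{proof}

\begin{lem}\label{cosets}
Let $t\in T^+$.
\begin{enumerate}
\item If $b\in ItI$ and $b\Delta$ meets $QI$, then $b\in(N_r\cap Q)tI$.
\item Let $H=G$ and let $t$ be strict. If $yItI$ meets $QyI$, then $y\in QwI$ for some Weyl element $w$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $bI=n_1tI$ with $n_1\in N_r$. By hypothesis $n_1tn_2t'\bar n\in Q$ for some $n_2t'\bar n\in\Delta$. We have $Q\cap NT\overline N=(Q\cap N)T(Q\cap\overline N)$, since the right side is closed and dense in the left. So $n=n_1tn_2t^{-1}$ lies in $N_r\cap Q$, and $bI=ntI$.

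(2) Some $b\in ItI$ fixes the point $Qy$ of $Q\backslash G$. It acts on $N_r=I\overline B/\overline B$ as a contraction, so it has a fixed point there. After conjugating by $N_r$ we have $b=t'\bar n$ with $t'\in tT_0$ and $\bar n\in\overline N_0$. The fixed point of the contraction $\bar m\mapsto\bar n^{-1}t'^{-1}\bar mt'$ of $\overline N_0$ conjugates $b$ to $t'$. The fixed points of the regular element $t'$ on $Q\backslash G$ are the $Qw$.
\end{proof}

Let $v_0\in\cD$ be evaluation at $1$. The vectors dual to the monomials are
\[\prod_\alpha\frac{(p^re_\alpha)^{m_\alpha}}{m_\alpha!}\,v_0,\qquad\text{of weight }\kappa^{-1}\nu,\text{ where }\nu=\sum m_\alpha\alpha .\]
So $\cD(M)$ consists of the formal sums of these vectors with bounded coefficients in $M$, and $\cD$ is a completed Verma module. If $t$ is strict, $\kappa(t)t$ multiplies such a vector by $\nu(t)$, and
\begin{equation}\label{height}|\nu(t)|\leq p^{-\mathrm{ht}(\nu)}.\end{equation}
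Hence a coefficient module involving only weights of large height has no cohomology of slope $\leq h$.

Choose a central cocharacter $z$ of $L$ with positive weights on $\fu$, and give the vector above the degree $\langle\nu,z\rangle$. A matrix coefficient of $\mathbb I\cap Q$ from degree $k$ to degree $k'$ is an analytic function, homogeneous of degree $k'-k$ under conjugation by $z$. Therefore $\Delta\cap L$ preserves degrees and $\Delta\cap Q$ preserves each $\cD^{\geq k}$. Moreover $I\cap U$ acts on $\cD^{[-b,b]}=\cD^{\geq-b}/\cD^{>b}$ through an algebraic representation of $U$.

Let $C^\bullet(M)=\bigwedge^\bullet\fu^\vee\otimes\cD(M)$ be the Chevalley--Eilenberg complex. Its weights are $\kappa^{-1}\gamma^{-1}\nu$, where $\nu$ is a sum of positive roots, possibly empty. The corresponding weight space is $W_\nu^\bullet\otimes_RM$ for a complex $W_\nu^\bullet$ of finite free $R$-modules. Let $C_k^\bullet(M)$ be the part where $\langle\nu,z\rangle=k$. Let $C^\bullet_{[\nu]}(M)$ be the part indexed by those $\nu'$ which agree with $\nu$ on the centre of $L_E$. Both are direct summands as complexes of $(\Delta\cap L)$-modules.

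\begin{df}
A sum $\nu$ of roots of $\fn\cap\bar\fu$ is \emph{isolated} if
\begin{enumerate}
\item[(a)] there is no root $\alpha$ of $\fn\cap\fl$ such that $\nu-\alpha$ is a sum of positive roots, and
\item[(b)] no weight $\nu'\neq\nu$ which is a sum of roots of $\fn\cap\bar\fu$ agrees with $\nu$ on the centre of $L_E$.
\end{enumerate}
\end{df}

For example $0$ is isolated, and $W_0^\bullet=R[-l]$. It is spanned by $\omega\otimes v_0$, where $\omega$ generates $\bigwedge^l(\fu/\fu\cap\bar\fn)^\vee$.

\begin{prop}\label{theta}
If $\nu$ is isolated, there is a map of complexes of $(\Delta\cap L)$-modules
\[\theta:\cD^L_{\kappa\gamma\nu^{-1}}(W_\nu^\bullet\otimes_RM)\to C^\bullet_{[\nu]}(M)\]
such that a power of any strict $t$ kills the cohomology of the cone of $\theta$.
\end{prop}
\begin{proof}
By (a), $\overline B\cap L$ acts on $W_\nu^\bullet$ by the character $\kappa^{-1}\gamma^{-1}\nu$. So we can define $\theta(\mu\otimes w)$ by integrating the orbit map of $w$ on $\mathbb I\cap L$ against $\mu$. This is an equivariant map of complexes which preserves weights.

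Let $\mathfrak h'$ be $p^s$ times a Chevalley lattice in $\mathrm{Lie}\,H$, with $s$ so large that $d\kappa(\mathfrak t')\subset R^\circ$. We first consider $\theta$ on the uncompleted Verma modules of $\mathfrak h'$ and $\fl'$ over $R^\circ$. Let $\Fil_\bullet$ be the Poincar\'e--Birkhoff--Witt filtration, and filter the term of degree $j$ by $\bigwedge^j\fu'^\vee\otimes\Fil_{\bullet+j}$. The graded complex is $\bigwedge^\bullet\fu'^\vee\otimes\Sym(\fn')$, with the Koszul differential of multiplication by $\fu'\cap\fn'$. Its cohomology is
\[\Big(\omega\wedge\textstyle\bigwedge^\bullet(\fu'\cap\bar\fn')^\vee\otimes\Sym(\fn'\cap\bar\fu')\Big)\otimes\Sym(\fn'\cap\fl').\]
By (b), the part of the first factor which contributes to $C^\bullet_{[\nu]}$ has the single weight indexed by $\nu$. By (a), it is the whole cohomology of $\mathrm{gr}\,W_\nu^\bullet$. The graded map of $\theta$ is multiplication by $\Sym(\fn'\cap\fl')$, so it is a quasi-isomorphism.

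The filtration is finite in each weight. So each weight space of the cone is an exact bounded complex of finite free $R^\circ$-modules, and it has a contracting homotopy over $R^\circ$. In the weight indexed by $\nu'$, the basis $\prod(p^se_\alpha)^{m_\alpha}v_0$ differs from the basis dual to the monomials by scalars of valuation $O(1+\mathrm{ht}\,\nu')$. By (\ref{height}), these homotopies assemble to a bounded operator after multiplication by a large power $t^k$. Thus $t^k$ is null-homotopic on the cone.
\end{proof}

We need one other isolated weight. The group $H_E$ is a product over the embeddings of $F^+$, and $W_\nu^\bullet$ is the corresponding tensor product. So we may consider one factor at a time.

\begin{lem}\label{gl5}
Consider a factor $\GL_5$ in which $B$ is upper triangular and the blocks of $Q$ are, in order, $\{2,5\},\{3\},\{1,4\}$; this is the word $\mathtt{yxoyx}$. The root $\beta$ of $E_{35}$ is isolated, and $W_\beta^\bullet$ is homotopy equivalent to $R\xrightarrow{\xi}R$ in degrees $3,4$, where $\xi=\langle d\kappa,\beta^\vee\rangle+1$.
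\end{lem}
\begin{proof}
The positive root vectors of $L$ are $E_{25}$ and $E_{14}$, of greater height than $\beta$. This gives (a). The root vectors of $\fn\cap\bar\fu$ other than $E_{35}$ are $E_{12},E_{13},E_{15},E_{45}$. They all have weight one under the scalars of the block $\{1,4\}$, which gives (b).

Here $\fu\cap\fn=\langle E_{23},E_{24},E_{34}\rangle$. By the previous proof, the cohomology of $\mathrm{gr}\,W_\beta^\bullet$ is free of rank one in degrees $3$ and $4$ and zero elsewhere. So it suffices to show $H^4(W_\beta^\bullet)=R/\xi$. The module $W_\beta^4$ has the basis $w_1=E_{53}^\vee\wedge\omega\otimes v_0$ and $w_2=E_{54}^\vee\wedge\omega\otimes E_{34}v_0$, and $W_\beta^3$ has rank three. Write $\omega=E_{34}^\vee\wedge\omega'$ and $d\kappa=(\kappa_1,\dots,\kappa_5)$. The differential is
\begin{align*}
\omega\otimes E_{35}v_0&\mapsto(\kappa_3-\kappa_5)w_1-w_2,\\
\omega\otimes E_{34}E_{45}v_0&\mapsto(\kappa_4-\kappa_5)(w_1+w_2),\\
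E_{54}^\vee\wedge\omega'\otimes v_0&\mapsto-(w_1+w_2).
\end{align*}
Its cokernel is $R/(\kappa_3-\kappa_5+1)$.
\end{proof}

\section{Vanishing of restriction to the Siegel boundary}\label{vanishing}
In this section we prove Theorem \ref{A}, for any $a$. Let $\wtK_p$ preserve $\Lambda$, and let $V$ be a finite $\cO$-module with a continuous action of $\wtK_p$.

Multiply the prime-to-$\ell$ level by a deep principal congruence subgroup of the group of similitudes with rational multiplier. This gives a neat level to which $V$ extends. Let $\sM$ be the corresponding PEL moduli scheme over $\overline\Z_\ell$, with residue field $k$. We use the following results of Lan (\cite[Thms 6.4.1.1, 7.2.4.1, 7.3.3.4]{Lan}, and \cite{Lan2} for the complex fibre).
\begin{itemize}
\item There is a smooth projective toroidal compactification $\overline\sM$ whose boundary is a relative normal crossings divisor. The universal abelian scheme extends to a semi-abelian scheme $A$ of dimension $g$.
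\item The determinant of the Hodge bundle $\omega_A$ comes from an ample line bundle on the minimal compactification.
\item Formally along a boundary stratum, $\overline\sM$ is smooth over a PEL moduli scheme $\sM'$ of the same kind with smaller $n$. The boundary has relative normal crossings over $\sM'$, and $A$ is formally an extension of the universal abelian scheme of $\sM'$ by a torus.
\end{itemize}

Let $\overline\sY\to\overline\sM$ classify the closed subgroup schemes of $A[\ell]$ which are locally isomorphic to $\mu_\ell^g$. It is a separated scheme, because $\mu_\ell^g$ is finite flat and $A[\ell]$ is quasi-affine over $\overline\sM$. It is \'etale over $\overline\sM$ by the rigidity of groups of multiplicative type [SGA3, IX 3.6]. Let $j:\sY\to\overline\sY$ be the part over $\sM$.

The special fibre $\overline\sY_k$ is the ordinary locus, where the Hasse invariant $\Ha$ does not vanish. Each connected component of $X$ is a connected component of $\sY(\C)$, the subgroup being given by $\Sigma$. Indeed, a positive rational multiplier which is a unit at all primes equals $1$.

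The determinant of the cocharacter group of the universal subgroup is an $\mathbb F_\ell^\times$-torsor on $\overline\sY$. Pushing it out along $\chi^{-1}$ gives a rank one sheaf $\mathcal K$ which extends the nebentypus. On $\overline\sY_k$ the Lie algebra of $A$ is the cocharacter group tensored with the structure sheaf. So there the dual torsor is that of $(\ell-1)$-th roots of $\Ha$, and $\mathcal K$ is a Kummer sheaf of $\Ha$. Put $\cF=V\otimes\mathcal K$ on $\sY$.

\begin{lem}\label{hasse}
At a non-ordinary closed point $x$ of $\overline\sM_k$ there are \'etale local coordinates $y_1,\dots,y_b,z_1,\dots,z_{d-b}$ such that the boundary is $y_1\cdots y_b=0$ and $\Ha$ is a unit times a homogeneous polynomial $q(z)$ of degree $e$, with $1\leq e\leq g$.
\end{lem}
\begin{proof}
First let $x\in\sM_k$. Let $\mathcal H=H^1_{\mathrm{dR}}(A)$, and let $\mathcal C\subset\mathcal H$ be the kernel of Verschiebung. Both $\omega_A$ and $\mathcal C$ are $\cO_F$-stable Lagrangian subbundles, $\mathcal C$ is horizontal, and $\Ha$ is the determinant of $\omega_A\to\mathcal H/\mathcal C\simeq\omega_A^{(\ell)}$.

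The isomorphisms of $(\mathcal H,\mathcal C)$ with the constant pair $(\mathcal H_x,\mathcal C_x)$ which respect $\cO_F$ and the pairing form a smooth scheme over a neighbourhood of $x$. The Gauss--Manin connection gives a section over the first infinitesimal neighbourhood. Extend it to an \'etale neighbourhood. Then $\omega_A$ defines a map to the variety of $\cO_F$-stable Lagrangians of $\mathcal H_x$. Its differential at $x$ is the Kodaira--Spencer isomorphism, so it is \'etale at $x$.

The stabilizers of $\omega_x$ and $\mathcal C_x$ are parabolic, so they contain a common maximal torus. Hence $\omega_x$ has an $\cO_F$-stable Lagrangian complement $\omega'$ with $\mathcal C_x=(\mathcal C_x\cap\omega_x)\oplus(\mathcal C_x\cap\omega')$. The nearby Lagrangians are the graphs of maps $z:\omega_x\to\omega'$, where $z$ runs through a vector space of dimension $d$. In these coordinates $\Ha$ is a unit times
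\[\det\big(z:\mathcal C_x\cap\omega_x\to\omega'/(\mathcal C_x\cap\omega')\big).\]
This is homogeneous of degree $e=\dim(\mathcal C_x\cap\omega_x)$, and $e\geq1$ because $x$ is not ordinary.

At a boundary point, $\Ha$ is formally a unit times the Hasse invariant of $\sM'$, since the Hasse invariant of a torus is a unit. The first case, applied to $\sM'$, gives the required coordinates in the completed local ring. Artin approximation gives them in the henselization.
\end{proof}

\begin{prop}\label{ordinary}
We have $H^i(\sY_k,\cF)=0$ for $i<d$.
\end{prop}
\begin{proof}
By d\'evissage we may assume that $V$ is a vector space over the residue field of $\cO$. Let $u:\sY_k\to\overline\sM_k$ be the inclusion. We claim that $Ru_*\cF$ vanishes at every non-ordinary point.

The sheaf $V$ is lisse on $\sM$, and the generic points of the boundary have characteristic zero. By Abhyankar's lemma [SGA1, XIII 5.3], it is \'etale locally pulled back from $\mathbb G_m^b$ by the coordinates $y$ of Lemma \ref{hasse}. So we may work at the origin of affine space, with the sheaf $V(y)\otimes\mathcal K(q(z))$.

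Blow up $z=0$. This does not change the open set $q\neq0$. A chart has coordinates $(s,z',y)$ with $z=s\cdot(1,z')$, so $q(z)=s^eq(1,z')$. On this chart our sheaf is the external product of $\mathcal K(s)^{\otimes e}$ with a sheaf in the other variables. The character $\chi^e$ is nontrivial in the residue field, so the direct image of $\mathcal K(s)^{\otimes e}$ vanishes at $s=0$. By the K\"unneth formula, the direct image of our sheaf vanishes on the exceptional divisor. Proper base change proves the claim.

It follows that $H^i(\sY_k,\cF)=H^i_c(\overline\sY_k,Rj_*\cF)$. This group is dual to $H^{2d-i}(\overline\sY_k,j_!\cF^\vee)$. As $\Ha$ is a section of a power of $\det\omega_A$, there is a proper map from $\overline\sY_k$ to an affine variety of dimension $d$ which is an open immersion on $\sY_k$. The derived direct image of $j_!\cF^\vee$ is the extension by zero of $\cF^\vee$. By Artin vanishing its cohomology is zero above degree $d$.
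\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\sZ\subset\overline\sM$ be the reduced closed subscheme where $A$ has maximal toric rank. It is the preimage of the zero-dimensional cusps and is proper over $\overline\Z_\ell$. Over $\sZ$, the group $A$ is an extension of an abelian scheme $A_0$ by a torus. If $a=0$, then $A_0=0$. Otherwise $\mathrm{Lie}\,A_0$ is supported on $\Phi$, so $A_0[\ell]_\Phi$ is of multiplicative type. The preimage of $A_0[\ell]_\Phi$ in $A[\ell]$ therefore lifts $\sZ$ to a closed subscheme of $\overline\sY$. Consider the diagram
\[\begin{array}{ccccc}
H^i(\sY_\C,\cF)&\xleftarrow{\ \sim\ }&H^i(\sY,\cF)&\longrightarrow&H^i(\sY_k,\cF)\\
\downarrow&&\downarrow&&\downarrow\\
H^i(\sZ_\C,Rj_*\cF)&\longleftarrow&H^i(\sZ,Rj_*\cF)&\xrightarrow{\ \sim\ }&H^i(\sZ_k,Rj_*\cF).
\end{array}\]
The upper left arrow is an isomorphism by smooth base change. The formation of $Rj_*\cF$ commutes with base change, because $\cF$ is tame along a relative normal crossings divisor [SGA4$\frac12$, Th.\ finitude, App.\ 1.3.3]. So the lower right arrow is an isomorphism by proper base change. If $i<d$, Proposition \ref{ordinary} shows that the left vertical arrow is zero. Thus each class in $H^i(X,V)$ vanishes on $X\cap W$ for some neighbourhood $W$ of the compact set $\sZ(\C)$ in $\overline\sY(\C)$.

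A small $W$ maps isomorphically onto a neighbourhood of $\sZ(\C)$ in $\overline\sM(\C)$. That neighbourhood contains the preimage of a neighbourhood of the zero-dimensional cusps. Consider the component of $Z$ represented by an adelic element $y$ with $y_\ell\in P(\Q_\ell)$. At its cusp, the torus has cocharacter lattice $y\Lambda\cap\sV_1$, and the homology of $A_0$ is $(y\Lambda\cap\sV_1^\perp)/(y\Lambda\cap\sV_1)$. So the subgroup which defines the lift of $\sZ$ is $y\Sigma$, the same one which defines $X$. Now $Z$ retracts onto a compact subset, and the geodesic action pushes compact subsets into any neighbourhood of the cusps. Hence the inclusion of $Z$ in the Borel--Serre compactification is homotopic to a map into $X\cap W$. This proves the first assertion.

The composite
\begin{equation}\label{dual}H^i_c(Z,V)\to H^i(\partial X,V)\to H_c^{i+1}(X,V)\end{equation}
is Poincar\'e dual to restriction in degree $2d-1-i$, for $V^\vee$ and $\chi^{-1}$. So it vanishes for $i\geq d$. The image of $H^i_c(Z,V)$ in $H^i(\partial X,V)$ then lifts to $H^i(X,V)$, which proves the second assertion.
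\end{proof}

\begin{cor}\label{AD}
Theorem \ref{A} holds with coefficients $\cD(M)$, on slope $\leq h$ parts.
\end{cor}
\begin{proof}
Let $\cD^\circ$ be an $I$-stable unit ball of $\cD(M)$. Each $\cD^\circ/p^k$ is a union of finite $I$-modules. So restriction for $i<d$, and the map (\ref{dual}) for $i\geq d$, vanish with these coefficients. With coefficients $\cD^\circ$ their images are therefore divisible by every $p^k$. The cohomology of $\cD^\circ$ projects to a bounded subset of the slope $\leq h$ part. That part is a finite $R$-module, hence separated, so both maps vanish on it.
\end{proof}

\section{Comparisons of boundary cohomology and cohomology of Levi subgroups}\label{comp}
We return to the notation of \S\ref{local}, with a tame level decomposed with respect to $Q$. Define $Z_Q$ by the formula for $Z$, so that $Z=Z_P$. It is a disjoint union of pieces indexed by the finite set $Q\backslash H(\Q_p)/I$. The piece of the identity is $X_Q$.

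The spherical Hecke operators preserve the pieces. The value of $u_t\phi$ on the piece $QyI$ involves only the values of $\phi$ on $QyItI$. By Lemma \ref{cosets}(1), both $Q\Delta$ and $Q\Delta\smallsetminus QI$ are stable under right multiplication by $\Delta$. Hence $H^*(X_Q,\cD(M))$ is a Hecke subquotient of $H^*(Z_Q,\cD(M))$, on which
\[u_t=\kappa(t)\sum_nnt,\qquad n\in(N_r\cap Q)/t(N_r\cap Q)t^{-1}.\]
The same holds for $H_c^*$ and $H_!^*$, since they too are direct sums over the pieces.

Let $\mathcal S$ be the unnormalized Satake map from $H$ to $L$: restrict to $Q$, then integrate over $U$. For an eigensystem $y=(\phi,\delta)$ of $L$ put
\[j_{B,\nu}(y)=\big(\phi\circ\mathcal S,\ \delta\cdot\nu\cdot(\epsilon\circ\gamma)^{-1}\big).\]

\begin{prop}\label{vanest}
There are compatible isomorphisms, with and without compact supports,
\[H^*(X_Q,\cD(M))\simeq\bigoplus_kH^*(X_L,C_k^\bullet(M)).\]
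On the right the spherical operators act through $\mathcal S$, and $u_t$ acts as $\kappa(t)|\gamma(t)|^{-1}[I_LtI_L]$, where $I_L=I\cap L$.
\end{prop}
\begin{proof}
By (\ref{height}) we may replace $\cD(M)$ by $V=\cD(M)^{[-b,b]}$ with $b$ large. Let $\Omega^\bullet$ be the polynomial de Rham complex of $Q/L\simeq U$. Then $V\otimes\Omega^\bullet$ is a $(\Delta\cap Q)$-equivariant resolution of $V$. Its $U$-invariants form the Chevalley--Eilenberg complex of $V$. As $V$ is an algebraic $U$-module, $V\otimes\Omega^j=(V\otimes\Omega^j)^U\otimes\cO(U)$.

An arithmetic subgroup of $U$ has no higher cohomology in $\cO(U)$, and its invariants are the constants. This follows, along a central series, from the surjectivity of the difference operator on polynomials. Now $X_Q\to X_L$ is a bundle of compact nilmanifolds. By the Leray spectral sequence, pullback is an isomorphism
\[H^*(X_L,\textstyle\bigwedge^\bullet\fu^\vee\otimes V)\simeq H^*(X_Q,V\otimes\Omega^\bullet)=H^*(X_Q,V),\]
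and likewise with compact supports.

A Hecke operator acts on a pullback through the images in $L$ of its coset representatives. This gives $\mathcal S$, and it gives the factor $[N_r\cap U:t(N_r\cap U)t^{-1}]=|\gamma(t)|^{-1}$. Finally $\bigwedge^\bullet\fu^\vee\otimes V$ is the finite direct sum of its graded pieces. These equal $C_k^\bullet(M)$ unless $|k|\geq b-O(1)$, and in that case neither contributes in slope $\leq h$.
\end{proof}

\begin{thm}\label{shift}
Let $\nu$ be isolated, and suppose that $W_\nu^\bullet\otimes_RM$ has cohomology $M'$ concentrated in degree $j$. Then $H^i_!(X_L,\cD^L_{\kappa\gamma\nu^{-1}}(M'))$ is a Hecke subquotient of $H_!^{i+j}(Z_Q,\cD(M))$, the two actions being related by $j_{B,\nu}$.
\end{thm}
\begin{proof}
By Proposition \ref{theta} and the hypercohomology spectral sequence, $u_t$ is nilpotent on the cohomology of $X_L$ with coefficients in the cone of $\theta$. So $\theta$ is an isomorphism in finite slope. By Proposition \ref{vanest}, $H^i(X_L,\cD^L(M'))$ is a direct summand of $H^{i+j}(X_Q,\cD(M))$. The same holds with compact supports, compatibly, and hence for interior cohomology. The operator $u_t$ of $L$ is $\kappa\gamma\nu^{-1}(t)[I_LtI_L]$. So the operator of $H$ is $\nu(t)\epsilon(\gamma(t))^{-1}$ times that of $L$.
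\end{proof}

In the other direction, we can describe all boundary points for $G$.

\begin{prop}\label{boundary}
Let $x\in\sE_G^\partial$. There are a proper standard parabolic subgroup $Q=LU$ of $G$, a Borel subgroup $B$ with $B\cap L$ standard, a sum $\nu$ of $B$-positive roots, and a point $y$ of an eigenvariety of $L$, such that $x=j_{B,\nu}(y)$. If $\kappa$ is the weight of $x$, then $d\kappa+\varrho_B-\nu$ is Weyl conjugate to $d\kappa+\varrho_B$.
\end{prop}
\begin{proof}
Let $M$ be the residue field of $\kappa$. Shrink the tame level to a principal congruence subgroup. Each boundary stratum is then a union of copies of some $Z_Q$, so $x$ occurs in some $H^*(Z_Q,\cD(M))$.

Preorder $Q\backslash G(\Q_p)/I$ by right multiplication by $\Delta$. The operators $u_t$ are block triangular for this preorder. The product of a strict element with an element of $T^+$ is strict. So by Lemma \ref{cosets}(2), a strict $u_t$ vanishes on each diagonal block containing no $QwI$. By Lemma \ref{cosets}(1), applied to $wBw^{-1}$, each $QwI$ forms a block by itself. After conjugating $B$, therefore, $x$ occurs in $H^*(X_Q,\cD(M))$, and so in some $H^*(X_L,C_k^\bullet(M))$. We may choose $w$ so that $B\cap L$ is standard.

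The centre of $U(\fl)$ acts on this finite-dimensional space and commutes with the Hecke operators. Extend $x$ by a character $\zeta$ of this centre which occurs together with $x$. By Casselman--Osborne \cite{CO}, the centre of $U(\mathfrak g)$ acts on the $\fu$-cohomology of any module through the Harish-Chandra map to the centre of $U(\fl)$. So $\zeta$ lies over the infinitesimal character of $\cD(M)$.

Filter $\mathcal A$ by the powers of the ideal of $\mathbb N_r\cap L$. High powers contribute nothing, by (\ref{height}). The graded pieces, tensored with $\bigwedge^j\fu$, are sections of homogeneous vector bundles on $\mathbb N_r\cap L$. Refine the filtration by $(\overline B\cap L)$-stable flags in the fibres. Dually, $C_k^j(M)$ is filtered by modules $\cD^L_{\kappa\gamma\nu^{-1}}(M)$, with $\nu$ a sum of positive roots. The pair $(x,\zeta)$ occurs in the cohomology of one of these, so $x=j_{B,\nu}(y)$. Let $\varrho_U$ be half the sum of the roots of $\fu$. Then
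\begin{equation}\label{rho}\varrho_B-\gamma=\varrho_{B\cap L}-\varrho_U,\end{equation}
and with this identity the condition on $\zeta$ becomes the stated conjugacy.
\end{proof}

By the K\"unneth formula, $y$ is a tuple of points of eigenvarieties of smaller general linear groups.

\section{Embeddings of eigenvarieties}\label{embed}
By Fu's comparison theorem \cite[Thm 1.2]{Fu} and Poincar\'e duality, his Jacquet modules of degree $d$ for $\wtG$ and for the parabolic induction are dual to $H^d_c(X,\cD)$ and $H_c^{d-1}(Z,\cD)$, with Hecke operators transposed. At a non-Eisenstein maximal ideal all of the latter is interior. We therefore make the following definition.

\begin{df}
The \emph{degree $d$ eigenvariety} of $\wtG$ is $\sE(H_c^d(X,\cD))$. The \emph{interior part of the induction eigenvariety} is $\sE(H_!^{d-1}(Z,\cD))$. We put $\wtE=\sE(H^d(X,\cD)/\mathrm{tors})$, where $\mathrm{tors}$ is the $R$-torsion. For $a=0$ we put $j_B(x)=j_{B,0}(x\otimes\chi)$.
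\end{df}

\begin{prop}\label{subq}
\begin{enumerate}
\item $H_!^{d-1}(Z,\cD)$ is a Hecke subquotient of $H_c^d(X,\cD)$.
\item For each nonzero ideal $M\subset R$, the module $H^d_!(Z,\cD(M))$ is a Hecke subquotient of $H^d(X,\cD(M))/\mathrm{tors}$. In particular it is supported on $\wtE$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Corollary \ref{AD}. If a class in $H_c^{d-1}(Z,\cD)$ dies in $H_c^d(X,\cD)$, then its image in $H^{d-1}(Z,\cD)$ is restricted from $X$, so it is zero. This proves (1).

For (2), the image of $H^d(X,\cD(M))$ in $H^d(Z,\cD(M))$ contains the interior cohomology. A class killed by $b\in R\smallsetminus\{0\}$ is the coboundary of a class in $H^{d-1}(X,\cD(M/bM))$. The latter class restricts to zero on $Z$, so the former does too. Finally $H^d(X,\cD(M))$ and $H^d(X,\cD)$ agree over the fraction field of $R$. So their torsion-free quotients have the same annihilator.
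\end{proof}

\begin{lem}\label{dense}
Let $\cW'$ be a connected component of $\cW$, or of the space of weights with a given finite order restriction to the centre. Let $\sC$ be an irreducible component of the eigenvariety of $H^i(X_H,\cD(\cO_{\cW'}))$ modulo $\cO_{\cW'}$-torsion. Then $\dim\sC=\dim\cW'$, and classical points of weights $\kappa_1k$ are Zariski dense in some nonempty affinoid open of $\sC$. Here $\kappa_1$ has finite order, and $k$ may be required to lie arbitrarily deep in the dominant chamber and to avoid finitely many proper affine subspaces.
\end{lem}
\begin{proof}
Locally the Hecke algebra is finite and torsion-free over $\cW'$. So $\sC$ has the stated dimension and maps onto a component of a Fredholm hypersurface. Its image in $\cW'$ is therefore Zariski open (\cite[\S6.4]{Che}) and contains a locally algebraic weight. A point above this weight has an affinoid neighbourhood whose irreducible components are finite and surjective over a ball. The slope is bounded on this neighbourhood, and the weights in question are Zariski dense in the ball. Now apply control.
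\end{proof}

The next lemma lets us use only degrees divisible by $f$.

\begin{lem}\label{centre}
Let $x\in\sE_G\smallsetminus\sE_G^\partial$, and let $\m\subset R$ be the maximal ideal of its weight. Then one of the following holds.
\begin{enumerate}
\item $H^i_!(X_G,\cD(\m))_x\neq0$ for some $i$ divisible by $f$.
\item Either $n=1$, or $n=2$ and $F=F^+$. Moreover a twist of $x$ lies on a component $\sC$ as in Lemma \ref{dense}, for $H=G$.
\end{enumerate}
\end{lem}
\begin{proof}
At $x$ all cohomology is interior, for every $M$. The central units in the level form a free abelian group $Z_K$ of rank $f-1$. The weight $\kappa$ of $x$ is trivial on $Z_K$, because the cohomology in weight $\kappa$ is nonzero. So the character $\kappa^{-1/n}$ of a small open subgroup of $(\cO_F\otimes\Z_p)^\times$ extends to an id\`ele class character which is unramified outside $p$ and trivial at infinity. Twisting by it, we may assume that $\kappa$ has finite order on the centre. Let $\cW'$ be the component through $\kappa$ of the space of weights with this central character, and put $R'=\cO(\Omega\cap\cW')$.

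Let $\Gamma$ be the fundamental group of a component of $X_G$. The determinant identifies $\bigwedge^*\Hom(\cO_F^\times,E)$ with $H^*(Z_K,E)$. For modules $V$ on which $Z_K$ acts trivially, the Leray--Hirsch theorem therefore gives
\begin{equation}\label{LH}H^*(\Gamma,V)=H^*(\Gamma/Z_K,V)\otimes\textstyle\bigwedge^*\Hom(\cO_F^\times,E),\end{equation}
functorially in $V$ and compatibly with Hecke operators. So the cokernel of
\[H^*(X_G,\cD(R'))_x\to H^*(X_G,\cD(R/\m))_x\]
is either zero or nonzero in $f$ consecutive degrees.

Suppose that (1) fails. The sequence $0\to\m\to R\to R/\m\to0$ shows that the cokernel vanishes in all degrees congruent to $-1$ modulo $f$. So it is zero. A minimal free complex computing $H^*(X_G,\cD(R'))_x$ then has zero differentials. Hence this cohomology is free and nonzero, and $x$ lies on a component $\sC$ as in Lemma \ref{dense}.

The points outside $\sE_G^\partial$ form a dense Zariski open of $\sC$. The classical points of Lemma \ref{dense} which lie in it are interior and have regular weight, so they are cuspidal. By purity \cite[Lemme 4.9]{Clo}, the sum $k_{\tau,j}+k_{\tau c,n+1-j}$ is independent of $j$. Outside the cases listed in (2), this is a nontrivial condition on the lattice $\sum_jk_{\tau,j}=0$. That contradicts Lemma \ref{dense}.
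\end{proof}

By Johansson--Newton \cite[\S5.4]{JN}, the reduced space $\sE_G^{\mathrm{red}}$ carries a continuous $n$-dimensional determinant $\rho$ of $\Gal_F$, unramified outside $S$ and compatible with the spherical Hecke operators. Let $m$ be the dimension of the standard representation of the dual group. Thus $m=n$ for $G$, while $m=2n+1$ or $2n+a$ for $\wtG$. We normalize Galois representations so that Frobenius has the Satake parameter twisted by $|\cdot|^{(1-m)/2}$.

The map $\mathcal S$ twists Satake parameters by $|\varrho_U|^{-1}$. So if $x'$ is a point for $G'$ with Galois representation $\rho_{x'}$, the eigensystem $j_{B,\nu}(x\otimes\chi,x')$ corresponds to
\begin{equation}\label{sum}\rho_x\chi\epsilon^{n-m}\ \oplus\ \rho_{x'}\epsilon^{-n}\ \oplus\ \rho_x^{c\vee}\chi^{-1}\epsilon^{1-n}.\end{equation}
If $a=0$, the middle term is $\epsilon^{-n}$ in the symplectic case and is absent in the unitary case. Likewise, in Proposition \ref{boundary}, $\rho_x$ is a sum of cyclotomic twists of the representations attached to the factors of $y$. In particular it is reducible.

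\begin{proof}[Proof of Theorem \ref{B}]
Part (1) follows from Proposition \ref{subq}(1), since the Hecke algebra of a subquotient is a quotient of the Hecke algebra.

Let $\sC$ be a reduced closed subvariety of $\sE_G$, mapped to $\widehat T$ through $j_B$. Let $\sC_B\subset\sC\times_{\widehat T}\wtE$ be the closed subspace on which the spherical operators match. As these operators generate the structure sheaf of $\wtE$ over $\widehat T$, the space $\sC_B$ is a closed subspace of $\sC$. Its points are the $x$ with $j_B(x)\in\wtE$. If it contains every point, then $\sC_B=\sC$ and we get a finite morphism $j_B:\sC\to\wtE$.

This morphism is a closed embedding. Indeed, over an affinoid of $\widehat T$ let $A$ be the ring of $\sC$, and let $A'\subset A$ be the image of the ring of $\wtE$. It is a closed subalgebra, so by Chebotarev it contains all values of the trace of (\ref{sum}). Inertia at a place above $\ell$ acts on the summands by the distinct characters $\chi,1,\chi^{-1}$. Averaging over inertia against $\chi^{-1}$ shows that $A'$ contains all traces of $\rho$. Hence it contains all spherical operators of $G$, and $A'=A$.

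Theorem \ref{shift} with $\nu=0$ and Proposition \ref{subq}(2) show that
\begin{equation}\label{crit}H_!^{i(B)}(X_G,\cD(M))_x\neq0\text{ for some ideal }M\quad\Longrightarrow\quad j_B(x)\in\wtE .\end{equation}
Taking $M=R$ gives (2). Its last assertion follows from Lemma \ref{count}, since $\dim X_G=d-1$.

In (3), every multiple of $f$ between $0$ and $d$ is of the form $i(B)$, by Lemma \ref{count}. By Lemma \ref{centre} and (\ref{crit}), the finitely many closed sets $\sC_B$ cover the dense open $\sC\smallsetminus\sE_G^\partial$. Since $\sC$ is irreducible, one of them is all of $\sC$.
\end{proof}

\begin{rem}\label{sharp}
Let $n=1$, and let $F\neq\Q$ be totally real with one place above $p$. For either shuffle $B$, the component of the trivial character contains points $x=\epsilon^k$ such that $j_B(x)$ has slope zero and very regular dominant weight. By control, the cohomology of $X$ at $j_B(x)$ is classical Eisenstein cohomology. By Harder \cite{Har} it is a sum of shifts of $\bigwedge^*E^{f-1}$, so its Euler characteristic is zero. In regular non-parallel weights the cohomology is concentrated in degree $d$. So this Euler characteristic is, up to sign, the generic rank of $H^d(X,\cD)_{j_B(x)}$. Hence $j_B(x)\notin\wtE$.
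\end{rem}

\section{An application to trianguline representations}\label{app}
Fix a place $v\mid p$ of $F$. A Borel subgroup $B$ orders the weights of the standard representation of the dual group. This gives homomorphisms $\mu_1,\dots,\mu_m:F_v^\times\to T$. Concretely, $\mu_j(z)$ multiplies the $j$-th basis vector at $v$ by $z$ and, for $\wtG$, multiplies the dual basis vector by $z^{-c}$. In the symplectic case a trivial $\mu_{n+1}$ is inserted in the middle of the list. The \emph{parameter} of a point $(\phi,\delta)$ is
\begin{equation}\label{eta}\eta_j=(\delta\circ\mu_j)\,\epsilon^{1-j}\qquad(1\leq j\leq m).\end{equation}
We have $\langle\varrho_B,\mu_j\rangle=\frac{m+1}2-j$. So by (\ref{rho}) the parameter of $j_{B,\nu}(y)$ is
\begin{equation}\label{param}\big(\sigma_j\cdot(\nu\circ\mu_j)\big)_j .\end{equation}
Here $\sigma$ is the shuffle of the parameters of the summands of the Galois representation, each twisted or dualized in the same way as the summand.

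\begin{df}
Let $V$ be an $m$-dimensional representation of $\Gal_{F_v}$ and $\eta$ an $m$-tuple of characters of $F_v^\times$. The pair $(V,\eta)$ is \emph{refined} if
\begin{enumerate}
\item[(i)] for each $\tau$, the $\tau$-Sen weights of $V$ are the $\wt_\tau(\eta_j)$;
\item[(ii)] $D_{\mathrm{rig}}(V)$ has a triangulation $\Fil_\bullet$ of parameter $\eta'$, with every $\eta_j/\eta_j'$ algebraic;
\item[(iii)] $\sum_{i\leq j}\wt_\tau(\eta_i/\eta_i')\geq0$ for all $j$ and $\tau$.
\end{enumerate}
It is \emph{strongly refined} if (iii) also holds with the sum restricted to those $i$ for which $\wt_\tau(\eta_i)$ lies in any given class modulo $\Z$. It is \emph{exact} if one can take $\eta'=\eta$.
\end{df}

The nonzero submodules of $\cR(\eta)$ are the $\cR(\eta\prod\tau^{k_\tau})$ with all $k_\tau\geq0$ \cite[Cor.\ 6.2.9]{KPX}. So Theorem \ref{C} follows once $(\rho_x,\eta)$ is shown to be refined. We will use the following observation, in which $t$ is the usual period and $\nabla$ is the derivative of the action of $\Gamma$.

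\smallskip
$(*)$ \emph{For an inclusion of $\nabla$-stable $E[[t]]$-lattices of equal rank, the sum of the Sen weights in a class modulo $\Z$ for the smaller lattice exceeds that for the larger lattice by a nonnegative integer.}
\smallskip

Indeed, an inclusion of colength one raises a single weight by $1$.

The next result is a variant of the global triangulation theorems of \cite[\S6.3]{KPX} and \cite{Liu}. We need the inequalities for each class in order to pass to direct summands.

\begin{prop}\label{spread}
Let $\sC$ be an irreducible reduced rigid space with a continuous $m$-dimensional pseudocharacter $\rho$ of $\Gal_F$ and continuous characters $\eta_j:F_v^\times\to\cO(\sC)^\times$. Suppose that the points $y$ with $(\rho_y,\eta_y)$ exact are Zariski dense in a nonempty affinoid open. Then $(\rho_y,\eta_y)$ is strongly refined for all $y$.
\end{prop}
\begin{proof}
We may assume that $\sC$ is normal. Let $\mathcal U$ be a connected affinoid open in which exact points are dense. By \cite[Lem.\ 7.8.11]{BC} there is a projective, generically finite surjection $Y\to\mathcal U$, with $Y$ integral, over which $\rho$ is the trace of a representation on a vector bundle. Its fibres are semisimple on a dense Zariski open. Let $D$ be its $(\varphi,\Gamma)$-module at $v$.

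The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change \cite[Thms 4.4.3, 4.4.5]{KPX}. So the lines of nonzero maps $\phi_j:\cR(\eta_1\cdots\eta_j)\to\bigwedge^jD$ form a projective scheme over $Y$. In the product of these schemes let $\overline Y$ be cut out by the Pl\"ucker relations of the full flag variety. Over a field the Robba ring is a finite product of B\'ezout domains. So a point of $\overline Y$ is a triangulation $\Fil_\bullet$ of a fibre of $D$ such that $\cR(\eta_1\cdots\eta_j)$ embeds in $\det\Fil_j$ for all $j$. Its parameter is $\eta$ precisely on the Zariski open $\overline Y^\circ$ where each $\phi_j$ is nonzero modulo $t$ at each $\tau$.

The image of $\overline Y^\circ$ in $Y$ is dense. By Chevalley's theorem the exact points contain a dense Zariski open of $\mathcal U$. They are therefore dense in every connected affinoid which meets $\mathcal U$. As $\sC$ is connected, we may now take $\mathcal U$ to contain any given point $y$.

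The closure of $\overline Y^\circ$ surjects onto $\mathcal U$. Choose a point of it above $y$, and a germ of a smooth curve mapping to that point and generically into $\overline Y^\circ$. Let $s$ be a local parameter on the curve. Fix $\tau$, and let $\mathbf D$ be the completion at $s=0$ of a component above $\tau$ of $D_{\mathrm{dif}}^+$ of the pulled back family. It is a free $E[[s,t]]$-module with an operator $\nabla$. Put
\[\mathbf D_j=\{w\in\mathbf D:w\wedge\phi_j=0\}.\]
This module is $\nabla$-stable and reflexive of rank $j$, hence free. After localizing at the prime $(t)$, the $\mathbf D_j$ form a flag of direct summands whose determinants are generated by the $\phi_j$. So $\nabla$ has characteristic polynomial $\prod_{i\leq j}(X-\wt_\tau\eta_i)$ on $\mathbf D_j/t$.

The quotient $\mathbf D/\mathbf D_j$ is torsion-free, so $\mathbf D_j/s$ injects into $\mathbf D/s$. Its image is a sublattice of the lattice of $\Fil_j$ at the closed point. For $j=m$ this gives (i). For general $j$, the observation $(*)$ gives the strong form of (iii). So the fibre at the closed point is strongly refined.

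It remains to pass to the semisimplification. Let $D_1$ be a saturated submodule of the fibre, with quotient $D_2$. The submodule $(\Fil_j\cap D_1)\oplus\mathrm{im}(\Fil_j)$ of $D_1\oplus D_2$ has the same determinant and Sen weights as $\Fil_j$. The saturations of these submodules form a triangulation, which satisfies the required inequalities by $(*)$.
\end{proof}

We now recall what is known at classical points.

\begin{thm}\label{classical}
Let $H=\wtG$, or let $H=G$ with $n=2$ and $F=F^+$. Let $k$ be a dominant weight outside a certain finite union of affine hyperplanes. Let $\pi$ be an irreducible $H(\mathbb A^\infty)$-subquotient of the cohomology with coefficients $V_k^\vee$. Then $\pi$ has an $m$-dimensional Galois representation, compatible with $\pi$ at the unramified primes other than $p$. It is de Rham at $v$, with weights $\wt_\tau(k\circ\mu_j)+1-j$. If $\pi_p$ is an irreducible normalized principal series induced from $\lambda$, then the semisimplified Weil--Deligne representation at $v$ is $\bigoplus_j(\lambda\circ\mu_j)|\cdot|^{(1-m)/2}$.
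\end{thm}
\begin{proof}
This combines known results. By Franke \cite{Fra}, $\pi$ is a subquotient of an induction of a cuspidal representation of a Levi subgroup, with the infinitesimal character of $V_k$. Purity \cite[Lemme 4.9]{Clo} puts $k$ on one of finitely many hyperplanes, unless each general linear factor is $\GL_1$, or $\GL_2$ over a totally real field. Off finitely many further hyperplanes, the Arthur parameter of the classical factor is generic. By \cite{Art}, \cite{Mok} and \cite{KMSW}, that factor transfers, compatibly with local parameters, to an isobaric sum of conjugate self-dual cuspidal representations. All the cuspidal constituents so obtained are twists of regular algebraic polarizable ones. Their Galois representations exist and satisfy local-global compatibility at all places, by \cite[Thm 2.1.1]{BLGGT} and \cite{Car}.
\end{proof}

\begin{cor}\label{strong}
Every point of $\wtE$ has a Galois representation, which is strongly refined for the parameter (\ref{eta}). The same holds on the components in Lemma \ref{centre}(2) with $n=2$.
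\end{cor}
\begin{proof}
Consider an irreducible component, and the classical points of weights $\kappa_1k$ given by Lemma \ref{dense}. By \cite[Prop.\ 7.1.1]{Che} their Galois representations interpolate to a pseudocharacter. By Proposition \ref{spread} it suffices to show that these points are exact when $k$ is deep enough.

Such a point comes from a $\pi$ for which $\pi_p$ embeds in the normalized induction of $\lambda=\delta k^{-1}|\varrho_B|$. The valuations of the values of $\delta$ on fixed elements are bounded on our affinoid. So the value of $\lambda$ at $\alpha^\vee(p)$ has valuation very far from zero for each relative coroot $\alpha^\vee$. Thus $\lambda$ is regular and avoids all reducibility points, and the induction is irreducible. For the same reason the Frobenius eigenvalues of the characters in Theorem \ref{classical} have valuations far apart. So the Weil--Deligne representation is their direct sum.

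Their ordering gives a triangulation. Its parameter $\eta'$ is obtained from $\eta$ by permuting the weights at each $\tau$. The weights of $\eta$ decrease with $j$. So $\prod_{i\leq j}\eta_i/\eta_i'=\prod\tau^{b_\tau}$, where each $b_\tau$ is either zero or at least the smallest gap between weights. As $D_{\mathrm{rig}}$ is \'etale, $\prod_{i\leq j}\eta_i'(p)$ is integral. This bounds $\sum b_\tau$ independently of $k$. Hence all $b_\tau$ vanish when $k$ is deep enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Hansen's locally symmetric spaces are formed with the full centre and a connected maximal compact subgroup. By (\ref{LH}), each point of his eigenvariety is a point of some $\sE_G$ after a twist by a finite order character with suitable signs. Twisting does not affect the assertion, and we may shrink the tame level. We show by induction on $n$ that $(\rho_x,\eta)$ is refined for all $x\in\sE_G$. For $n=1$ this is class field theory.

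\emph{Boundary points.} Let $x=j_{B,\nu}(y)$ as in Proposition \ref{boundary}. By induction the summands of $\rho_x$ are refined. Shuffling their triangulations shows that $(\rho_x,\sigma)$ is refined, with $\sigma$ as in (\ref{param}). The passage from $\sigma$ to $\eta$ preserves (ii). It preserves (iii) because $\nu$ is a sum of positive roots. It preserves (i) by the Weyl conjugacy in Proposition \ref{boundary}.

\emph{Passage to $\wtG$.} Now let $x\notin\sE_G^\partial$. Case (2) of Lemma \ref{centre} is covered by Corollary \ref{strong}. So we may assume that $H_!^{fe}(X_G,\cD(\m))_x\neq0$ for some integer $e$. Twist $x$ by an id\`ele class character which factors through $N_{F/\Q}$ and has weight $s$, to be chosen later. We construct a point $\tilde x\in\wtE$ in three cases.

\begin{enumerate}
\item[(A)] Suppose that $F=F^+$ or $e\notin\{2,n^2-2\}$. Take $a=0$ and a shuffle with all $i_v=e$, using Lemma \ref{count}. Then $\tilde x=j_B(x)$ lies on $\wtE$ by (\ref{crit}).

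\item[(B)] Suppose that $F\neq F^+$, $e\in\{2,n^2-2\}$ and $n\geq3$. Take $a=2$ and a shuffle with all $i_v=e$. The space $X_{G'}$ is a finite set. A finite order character of the determinant with the required nebentypus therefore gives a point $x'$ in $H^0(X_{G'},\cD)$. Let $M$ be the ideal generated by $\m$ over the weight space of $G\times G'$. By the K\"unneth formula, $(x\otimes\chi,x')$ occurs in $H_!^{fe}(X_{G\times G'},\cD(M))$. By Theorem \ref{shift} and Proposition \ref{subq}(2), $\tilde x=j_{B,0}(x\otimes\chi,x')$ lies on $\wtE$.

\item[(C)] Suppose that $F\neq F^+$ and $n=e=2$. Take $a=1$, so that $d=6f$. At split places choose $i_v=2$, and at non-split places choose the word $\mathtt{yxoyx}$. Extend each embedding of $F^+$ at a non-split place to an embedding $\tau$ of $F$. Let $\nu$ be the sum of the corresponding roots $\beta_\tau$ of Lemma \ref{gl5}. It is isolated, and $W_\nu^\bullet$ is equivalent to the Koszul complex of the $\xi_\tau$, ending in degree $4f$.

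Each $\xi_\tau$ is the $\tau$-weight on the torus $G'$ minus a function on the weight space of $G$. So the $\xi_\tau$ form a regular sequence, and $R/(\xi_\tau)_\tau$ is flat over the weight space of $G$. With $M$ as in (B), Theorem \ref{shift} applies with $j=4f$ and $M'=\m\otimes R/(\xi_\tau)_\tau$. The level subgroup of $G'$ meets $G'(\Q)$ trivially, so $G'$ has characters of every weight with the required nebentypus. Choose one, $x'$, for which all $\xi_\tau$ vanish and the weights at split places are zero. By flat base change, $(x\otimes\chi,x')$ occurs in $H_!^{2f}(X_{G\times G'},\cD(M'))$. So $\tilde x=j_{B,\nu}(x\otimes\chi,x')$ lies on $\wtE$.
\end{enumerate}

\emph{Separating the summand.} By Corollary \ref{strong} and Chebotarev, the representation (\ref{sum}) is strongly refined for the parameter $\tilde\eta$ given by (\ref{param}). Let $\Fil_\bullet$ be the triangulation and $\eta'$ its parameter. Write the $(\varphi,\Gamma)$-module as $D'\oplus D''$, where $D'$ belongs to the first summand. Let $J$ be the set of positions of the letter $\mathtt x$. We must show that $(D',(\sigma_j)_{j\in J})$ is refined.

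Each Sen weight of a summand, and each weight of a $\sigma_j$, has the form $b+s$, $b$ or $b-s$ with $b$ independent of $s$. Choose $s$ outside a countable set, so that weights of different forms are incongruent modulo $\Z$.

Suppose first that we are in case (A) or (B), or that $v$ is split over $F^+$. Then $\tilde\eta=\sigma$, and the form $b+s$ occurs exactly for $D'$ and for $j\in J$. This gives (i). The filtration $\Fil_\bullet\cap D'$ can jump at $j$ only if the weights of $\eta'_j$ are congruent to weights of $D'$, that is, only if $j\in J$. Similarly $\Fil_\bullet\cap D''$ can jump only outside $J$. Counting ranks gives
\begin{equation}\label{split}\Fil_j=(\Fil_j\cap D')\oplus(\Fil_j\cap D''),\end{equation}
since the right side is saturated of rank $j$. So $D'$ has a triangulation of parameter $(\eta_j')_{j\in J}$. Adding the inequalities for the classes of the form $b+s$ gives (iii).

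Finally suppose that we are in case (C) and $v$ is not split. Then $J=\{2,5\}$ and $\tilde\eta_2=\sigma_2$. The equation $\xi_\tau=0$ says that $\wt_\tau\sigma_3=\wt_\tau\sigma_5-1$. So the weights of $\tilde\eta$ are those of $\sigma$, with positions $3,5$ exchanged at $\tau$ and positions $1,3$ exchanged at $\tau c$. The middle summand of (\ref{sum}) is the character $\sigma_3$. Cancelling its weight and comparing the terms of the form $b+s$ gives (i).

At $\tau c$ the weight of $\sigma_3$ has the form $b-s$. The argument for (\ref{split}) needs only one embedding, so it applies with $\tau c$. Hence $D'$ has a triangulation of parameter $(\eta_2',\eta_5')$, which gives (ii). At every embedding the weight of $\tilde\eta_1$ has the form $b-s$ and that of $\tilde\eta_2$ has the form $b+s$. So the inequality for $j=2$ and the class of $\tilde\eta_2$ says that $\sigma_2/\eta_2'$ has nonnegative weights. By (i), $\sigma_2\sigma_5/\eta_2'\eta_5'$ has weight zero. This gives (iii) and completes the proof.
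\end{proof}

\end{document}
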